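\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\def\C{\mathbb C}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\cS{\mathcal S}
\def\HH{\mathbb H}
\def\G{\Gamma}
\def\p{\partial}
\def\l{\lambda}
\def\e{\varepsilon}

\begin{document}
\title{Characterizing Prym varieties via degenerate quadrisecants of the Kummer variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple principally polarized abelian variety is a generalized Prym variety if and only if its Kummer variety has one degenerate quadrisecant plane. Every type of tangency is allowed, and so are torsion points of contact. Four distinct coplanar points also suffice, with one configuration left open. For simple varieties of dimension at least six we also prove the analogue of Novikov's conjecture for the BKP equation.
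\end{abstract}

\section{Introduction}

Krichever \cite{K3} proved Welters' conjecture that one trisecant line of the Kummer variety forces an indecomposable principally polarized abelian variety (ppav) to be a Jacobian. The three points may be distinct, two may collide, or all three may collide \cite{K1}. Shiota's theorem on the KP equation \cite{S1} is the limit in which they collide at the origin. Here we weaken the hypothesis from three dependent points to four, again allowing collisions, and identify the simple ppav that satisfy it.

Beauville and Debarre \cite{BD} and Fay \cite{Fay} found that Kummer varieties of Pryms have quadrisecant planes. The known converses assume more than one such plane, or a special one. Debarre \cite{D} uses a one-parameter family, and Grushevsky and Krichever \cite{GK} use a symmetric pair. Ramified Pryms are characterized in \cite{K2} by a Schr\"odinger equation, and in \cite{S2} by the BKP equation together with further nondegeneracy conditions. See also \cite{Ab,T}.

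Let $X=\C^g/\Lambda$, $\Lambda=\mathbb Z^g+B\mathbb Z^g$, be a ppav with Riemann theta-function $\theta$, theta-divisor $\Theta$ and Kummer map $K:X\to|2\Theta|^\vee$. We write $\theta_b(z)=\theta(z+b)$ and denote its divisor by $\Theta_b$. A \emph{generalized Prym variety} is a limit of Prym varieties of \'etale double covers.

A \emph{quadrisecant} is a subscheme $\G\subset X$ of length four which $K$ embeds into a plane. Let $a_1,\dots,a_4$ be its points, repeated according to multiplicity. If $\G$ contains no trisecant, then it is Gorenstein, and there are three possibilities:

(i) the four points are distinct;

(ii) $\G$ is curvilinear, with multiplicities $(2,1,1)$, $(2,2)$, $(3,1)$ or $(4)$;

(iii) $\O_\G\cong\C[x,y]/(x^2,y^2)$.

\noindent We call $\G$ \emph{exceptional} if it is reduced, $2a_1=\dots=2a_4$ and $4a_1=0$. After lifting $\G$ to $\C^g$, we denote by $a\in\O_\G\otimes\C^g$ the vector of coordinate functions.

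\begin{theo}\label{main}
A simple ppav $X$ is a generalized Prym variety if and only if there is a non-exceptional subscheme $\G\subset X$ of length four, embedded by $K$, which satisfies the following equivalent conditions.

$(A)$ For some nonzero linear form $c$ on $\O_\G$ and all $z\in\C^g$,
\begin{equation}\label{hir}
c\big(\theta(z+a)\,\theta(z-a)\big)=0 .
\end{equation}

$(B)$ The scheme $K(\G)$ lies in a plane.

\noindent A simple generalized Prym variety has such a $\G$ of each type listed in {\rm(i)} and {\rm(ii)}.
\end{theo}

Thus the degenerate cases have no exception. For example, the analogue of the flex criterion is the single equation
\[
\frac{d^3}{dx^3}\Big|_{x=0}\ \omega(x)\,\theta(z+a(x))\,\theta(z-a(x))=0,
\]
where $\omega$ and $a$ are cubic polynomials with $\omega(0)\ne0$, $a'(0)\neq0$ and $2a(0)\notin\Lambda$.

Simplicity cannot be weakened to indecomposability (cf.\ \cite{BD}). If $X$ contains an elliptic curve $E$ with $\Theta\cdot E=2$, then $K(E)$ is a conic. Such $X$ depend on $1+g(g-1)/2$ moduli, which for $g\ge7$ exceeds the $3g$ moduli of Pryms. We do not know whether an exceptional quadrisecant forces a simple ppav to be a Prym variety.

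Riemann's addition formula shows that $(A)$ and $(B)$ are equivalent. Their necessity follows from \cite{BD,Fay}: for points $x_1,\dots,x_4$ of a symmetric Abel--Prym curve, the points $K(x_k-\frac12\sum x_i)$ are coplanar. This property passes to limits of such curves. It then passes to divisors of degree four supported at general points of a component of the limit.

For sufficiency, we eliminate variables between translates of (\ref{hir}) and obtain a quadratic relation among four sections of $\O_\Theta(3\Theta)$. In case (i) these sections are the cubic expressions of condition $(C)$ in \cite[Theorem 1.2]{K3}. A result on symmetric divisors (Section 2) forces two of them to be proportional, as in condition $(C)$ of \cite{GK}. This makes a certain sheaf of rank one symmetric. A count of formal wave solutions (Section 3), which replaces the recursion of \cite{K3}, then produces a curve. At torsion points the count has to be made over the dual numbers. Section 4 identifies $X$ with the Prym variety of the curve, and Section 5 proves the quadratic relation and completes the argument.

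The count over the dual numbers also applies when everything collides at the origin. This case is treated in the last section.

\begin{theo}\label{bkp}
Let $X$ be a simple ppav of dimension $g\ge6$. Suppose that there are vectors $U\ne0,V,W$ and a quadratic form $Q(t_1,t_3,t_5)$ such that, for all $z$, the function $\tau=e^{Q}\theta(z+t_1U+t_3V+t_5W)$ satisfies the BKP equation in Hirota's form,
\begin{equation}\label{bkpeq}
(D_1^6-5D_1^3D_3-5D_3^2+9D_1D_5)\,\tau\cdot\tau=0 .
\end{equation}
Then $X$ is a Jacobian, or the Prym variety of a double cover of possibly nodal curves with exactly two smooth branch points.
\end{theo}

Conversely, double covers of smooth curves with two branch points are known to give such solutions \cite{DJKM}.

Jacobians and all ppav of dimension at most five are generalized Pryms \cite{B}. \emph{From now on $X$ is simple, is not a Jacobian, and $g\ge6$.} By \cite{K1,K3} it has no trisecant.

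\section{Symmetric divisors}

The divisor $\Theta$ is normal with rational singularities \cite{EL}. Only hyperelliptic Jacobians have $\dim{\rm Sing}\,\Theta=g-3$ \cite{HJ,MP}, so $\Theta$ is smooth in codimension two. By the Lefschetz theorem, ${\rm Pic}\,X={\rm Pic}\,\Theta$. The sections of $\O_\Theta(\Theta_b)$ are the multiples of $\theta_b$ if $b\ne0$, and the derivatives $\p_V\theta$ if $b=0$. We write $Z^*$ for the image of $Z$ under $-1$, and call $Z$ symmetric if $Z^*=Z$.

We need a standard consequence of the Bernstein--Gelfand--Gelfand correspondence. Its combination with generic vanishing goes back to \cite{LP}.

\begin{lem}\label{bgg}
Let $\dim W=d$, and let $N$ be a graded $\bigwedge W$-module which vanishes in degrees below $k$. Suppose that for each nonzero $v\in W$ the complex $(N,v)$ is exact in degrees $k,\dots,k+d-1$. Then $\bigwedge^dW\otimes N^k\to N^{k+d}$ is injective.
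\end{lem}
\begin{proof}
On $\mathbb P^{d-1}$ we have an exact sequence
\[
0\to N^k\otimes\O(-d)\to\dots\to N^{k+d-1}\otimes\O(-1)\to\mathcal Z\to0,\qquad \mathcal Z\subset N^{k+d}\otimes\O .
\]
It identifies $N^k\otimes H^{d-1}(\O(-d))$ with $H^0(\mathcal Z)\subset N^{k+d}$. Comparison with the free module $\bigwedge W\otimes N^k$ shows that this injection is the multiplication map.
\end{proof}

\begin{lem}\label{cartier}
Every symmetric Weil divisor on $\Theta$ is Cartier.
\end{lem}
\begin{proof}
Let $I^k=IH^k(\Theta,\C)$. By the decomposition theorem \cite{Sa1}, $I^*$ is a direct summand of the cohomology of a resolution $\widetilde\Theta$. For $k\le g-1$ the map $H^k(X)\to I^k$ is injective by hard Lefschetz. Its cokernel has Hodge types $(p,k-p)$ with $1\le p\le k-1$, because $H^k(\widetilde\Theta,\O)=H^k(X,\O)$. Let $M^k\subset I^{k-1,1}$ be the subspace on which $-1$ acts by $(-1)^k$, and put
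\[
N^k=M^k/H^{k-1,1}(X),\qquad k\le g-1 .
\]
This is a module over $\bigwedge H^{1,0}(X)$ which vanishes for $k\le1$.

It suffices to prove that $N^2=0$. Indeed, $I^2$ injects into $H^2(\Theta_{\rm reg})$ with the same image as $H^2(\widetilde\Theta)$. So the class of a symmetric divisor lies in $M^2$, and then comes from $X$. Since ${\rm Pic}^0X={\rm Pic}^0\widetilde\Theta$, the divisor is $\mathbb Q$-Cartier. Every $\mathbb Q$-Cartier divisor on $\Theta$ is Cartier, because its local index-one covers are \'etale by purity \cite[X.3.4]{SGA}.

\emph{Step 1: $N^{g-1}=0$.} The intersection $D$-module lies in $\O_X(*\Theta)/\O_X$. Its Hodge filtration is contained in the pole order filtration, and $F_0=\O_\Theta(\Theta)$ since the singularities are rational \cite{Sa2}. Thus $G=F_1/F_0\subset\O_\Theta(2\Theta)$, and the graded de Rham complex gives an exact sequence
\[
H^0(\Omega^g_X\otimes G)\to I^{g-2,1}\to H^1(\Omega_X^{g-1}\otimes\O_\Theta(\Theta)).
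\]
All sections of $\O_\Theta(2\Theta)$ are even, so $-1$ acts on the first term by $(-1)^g$. (Evenness is exploited differently in \cite{HJ,MP}.) Hence $M^{g-1}$ injects into the last term, whose dimension is $g\binom g2=h^{g-2,1}(X)$.

\emph{Step 2: for $0\ne v\in H^{1,0}(X)$, the complex $(I^*,v)$ is exact in degrees $\le g-2$.} Let $\rho_t=\exp(tv)$ be the corresponding local systems. For a constructible complex $\mathcal C$ and small $t\neq0$, semicontinuity gives
\[
\dim H^k(\mathcal C\otimes\rho_t)\le\dim H^k(H^*(\mathcal C),v).
\]
For the direct image of $\C_{\widetilde\Theta}$ this is an equality, by the $dd^c$-lemma. So it is an equality for each direct summand. On a simple abelian variety, a perverse sheaf twisted by all but finitely many characters has cohomology only in the middle degree \cite{KW}. The claim follows.

Suppose that $x\in M^k$, $k\le g-2$, and that $vx=y\in H^{k,1}(X)$. If $vy=0$ in $H^*(X)$, then $y=vy'$ and $x-y'\in vM^{k-1}$. For $k\le g-3$ the condition $vy=0$ holds automatically. So $(N,v)$ is exact in degrees $\le g-3$.

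\emph{Step 3: a second grading.} Let $T$ be a maximal torus of the complexified Mumford--Tate group of $H^*(X)\oplus I^*$ which contains the Hodge cocharacter $\mu$. The conjugates of $\mu$ under this group and ${\rm Aut}\,\C$ generate the group. Those lying in $T$ therefore generate $T$, since a Weyl-invariant subtorus is a maximal torus of a normal subgroup.

The torus $T$ does not act on $H^{1,0}(X)$ by scalars. Otherwise $H^1(X)$ would have only two weights, so its irreducible constituents would have dimension at most two and fall into at most two isomorphism classes. This would give $\dim{\rm End}_{\mathbb Q}X\ge g^2/2>2g$, which is impossible for simple $X$.

Choose a conjugate of $\mu$ in $T$ which is not scalar on $H^{1,0}(X)$. It defines a multiplicative grading $p'$, compatible with the Hodge decomposition and with $-1$. On every rational Hodge subquotient, $p'$ takes the same values as $p$. In particular $1\le p'\le k-1$ on $N^k$, and $H^{1,0}(X)=W_0\oplus W_1$ with $p'=i$ on $W_i\ne0$. Replacing $p'$ by $k-p'$ if necessary, we may assume that $d=\dim W_1\ge3$.

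Let $N'\subset N$ be the part where $p'=d-2$. Lemma \ref{bgg}, applied to a subspace of $W_1$ of dimension $d-3$, embeds $N^2$ into $(N')^{d-1}$. The $\bigwedge W_0$-module $N'$ vanishes in degrees below $d-1$. It is exact in degree $g-2$ as well: there the class $vy$ of Step 2 lies in $H^{g-1,1}(X)$, where $p'\ge d-1$, so it is zero. Lemma \ref{bgg} for $W_0$ now embeds $(N')^{d-1}$ into $N^{g-1}=0$.
\end{proof}

\begin{lem}\label{classes}
Let $D,D'$ be nonzero effective symmetric divisors on $\Theta$.

{\rm(a)} If $D+D'\sim2\Theta$, then $D\sim\Theta_b$ and $D'\sim\Theta_{-b}$ for some $b\in X$.

{\rm(b)} If $D+D'\sim3\Theta$ and $h^0(D),h^0(D')\ge2$, then $D\sim\Theta$ or $D'\sim\Theta$.
\end{lem}
\begin{proof}
Suppose first that $D+D'\sim3\Theta$, and write $\O(D)=L|_\Theta$. Let $\l_1\le\dots\le\l_g$ be the eigenvalues of the endomorphism $\l$ of $X$ defined by $L$. The class $L\cdot\Theta$ is effective, so $\l_1+\l_2\ge0$. Also $H^0(L)\ne0$ or $H^1(L(-\Theta))\ne0$, so $\l_1>0$ or $\l_2\ge1$. The same statements hold for $3-\l$.

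If $\l$ is scalar, it equals $1$ or $2$. Otherwise no $\l_i$ is rational, so $|\prod_i P(\l_i)|\ge1$ for every monic polynomial $P$ with integer roots.

If $\l_1<0$ and $\l_g>3$, then $\l_1>-2$, $\l_g<5$, and the other eigenvalues lie in $(1,2)$. For $P=(x-1)(x-2)$ the product is at most $144/4^{g-2}<1$. If $\l_1<0$ and $\l_g<3$, then $\l_1>-3$ and the others lie in $(1,3)$. For $P=(x-1)(x-2)^2(x-3)$ the product is at most $600/4^{g-1}<1$. By symmetry, all eigenvalues therefore lie in $(0,3)$.

On this interval $x(x-1)(x-2)(x-3)=(x^2-3x+1)^2-1$ has absolute value less than one, except at $(3\pm\sqrt5)/2$. So these two numbers are the eigenvalues, each with multiplicity $g/2$. Then $h^0(L)=1$ and $H^1(L(-\Theta))=0$, whence $h^0(D)=1$. Thus in (b) we have $\l\in\{1,2\}$, and (b) follows.

In (a), add the divisor of a derivative $\p_V\theta$ to $D'$ and argue as above. The irrational case is excluded because $\l_{g-1}+\l_g\le4$, and $\l\ne2$ because $D'\ne0$.
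\end{proof}

Let $M$ be a finite-dimensional space with commuting operators $a=(a^1,\dots,a^g)$. Their joint eigenvalues are called its \emph{weights}. It defines a flat homogeneous bundle $\M$ on $X$ such that $\theta(z+a)w$, $w\in M$, are the sections of $\M(\Theta)$. Morphisms of such bundles correspond to morphisms of the spaces $M$, viewed as $\O_X$-modules of finite length \cite{Mu}. The line bundle of weight $b$ is $P_b=\O(\Theta_b-\Theta)$.

To a subscheme $\G_2\subset X$ of length two we attach the scheme
\[
Y=\{z:\ \theta(z+\cdot)|_{\G_2}=0\}.
\]
Its equations are $\theta_x=\theta_y=0$, in which case we write $Y=Y_{x,y}$, or $\theta_x=\p_U\theta_x=0$. Part (a) of the next lemma is the case of simple varieties in a conjecture of Debarre.

\begin{lem}\label{Y}
{\rm(a)} The scheme $Y$ is integral.

{\rm(b)} If no weight of $M$ lies in $\G_2$, then $H^0(X,\M(\Theta))=H^0(Y,\M(\Theta))$. Moreover, $\G_2$ is the largest subscheme on which $\theta(z+\cdot)$ vanishes for all $z\in Y$.

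{\rm(c)} The Jacobian determinant of the two equations of $Y$ with respect to two independent constant vector fields does not vanish identically on $Y$.
\end{lem}
\begin{proof}
(a) We may assume that $Y$ is the divisor on $\Theta$ of $\theta_\alpha$ or of $\theta'=\p_U\theta$. Suppose that $Y=Z+Z'$ with $Z,Z'>0$. By Lemma \ref{classes}, $Z+Z^*\sim\Theta_b$ and $Z'+Z'^*\sim\Theta_{-b}$. So in every such decomposition both parts have class $[\Theta]^2/2$. Hence they are prime and not $\mathbb Q$-Cartier, and $Z\ne Z'$, $Z\ne Z^*$.

Let $Y={\rm div}\,\theta_\alpha$. If $b\ne0,\pm\alpha$, then $\theta_\alpha\theta_{-\alpha}$, $\theta_b\theta_{-b}$ and $\theta^2$ are dependent, which gives a trisecant. If $b=0$, then $\theta_\alpha\theta_{-\alpha}=\p_V\theta\,\p_W\theta$ on $\Theta$. So $K(\alpha)$ lies in the span of $K(0)$ and $\p_V\p_WK(0)$, and this characterizes Jacobians \cite[Theorem 1]{G}.

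If $b=\pm\alpha$, then $2\alpha=0$ and $Z'=Z^*$. The class $[\Theta]^2/2$ is not integral on $\Lambda+\mathbb Z\alpha$, so translation by $\alpha$ does not preserve $Z$. Thus $z\mapsto-z-\alpha$ preserves both $Z$ and $Z'$. It acts by $(-1)^{g+1}$ on the double residues of forms with poles on $\Theta+\Theta_\alpha$. By the Koszul complex, these residues have codimension at most $\binom g2$ in $H^0(\omega_Y)$. But the constant $(g-2)$-forms on $Z$ and on $Z'$ span a subspace of dimension $2\binom g2$ on which the involution acts by $(-1)^g$. This is a contradiction.

Let $Y={\rm div}\,\theta'$. Then $Z'=Z^*$, and we argue in the manner of \cite{AD}. Consider the section equal to $\theta''$ on $Z$ and to $-\theta''$ on $Z'$. Near a smooth point of $\Theta$, write $\theta'\equiv\zeta_1\zeta_2$ modulo $\theta$. The section is then $\zeta_1'\zeta_2-\zeta_1\zeta_2'$. So it is regular in codimension one on $Y$, hence everywhere. It is odd, and $H^0(Y,\Theta)$ is spanned by $\theta''$ and the first derivatives, so it equals some $\p_V\theta$. Then $(D_U^4+3D_V^2)\theta\cdot\theta$ vanishes on $Y$. Dividing by $\theta'$ on $\Theta$, we see that it is a combination of $\theta^2$ and some $D_UD_W\theta\cdot\theta$. This is the KP equation, which is impossible by \cite{S1}.

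(b) Both statements follow from the Koszul resolution of $\O_Y$. For the second, vanishing on a finite scheme $\G\supset\G_2$ yields a module map $\O_{\G_2}\to\O_\G$ with $1\mapsto1$.

(c) Under adjunction, the determinant is the restriction of a nonzero constant $(g-2)$-form. Such a form cannot vanish on a subvariety of class $[\Theta]^2$.
\end{proof}

\section{Wave solutions}

Equations (\ref{hir}) and (\ref{bkpeq}) both provide the following data. The space $H$ has dimension eight and a nondegenerate quadratic form, and $a^1,\dots,a^g\in\mathfrak{so}(H)$ commute. The vector $h\in H$ is such that
\[
\psi(z)=\theta(z+a)h
\]
is isotropic for all $z$. Finally, some element of $SO(H)$ fixes $h$ and conjugates $a$ to $-a$.

Let $R$ be $\C$ or $\C[\epsilon]/(\epsilon^2)$. An \emph{edge} is an $a$-invariant isotropic direct summand $I\subset H\otimes R$ of rank two, such that $I^\vee$ is generated by $h$ and is the structure sheaf of a subscheme $\G_2\subset X_R$. Let $2m$ be the trace of $a$ on $I^\vee$. The scheme $Y$ attached to $\G_2$ is given by $\psi\in I^\perp$, and it is preserved by $\iota(z)=-z-2m$.

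Write $I^\perp/I=S^+\otimes S^-$, where $S^\pm$ are the half-spin modules. They have rank two, and $a$ acts on them with trace zero. On $Y$ the image of $\psi$ is a decomposable tensor. We assume that it is generically nonzero modulo $\epsilon$, so that it defines lines $\gamma^\pm(z)\subset S^\pm$. We also assume that $\gamma^+$ modulo $\epsilon$ is not a homogeneous subbundle. Let
\[
\F\subset\cS^+(\Theta_m)|_Y
\]
be the sheaf of sections lying in $\gamma^+$. We call $\gamma^+$ \emph{symmetric} if $\iota^*\F\cong\F$. This holds whenever $\gamma^+\circ\iota=\Phi\gamma^+$ for a constant $\Phi\in GL(S^+)$ which conjugates $a$ to $-a$.

Let $\cS$ be the homogeneous bundle of the spinor module of $H$. Clifford multiplication by $\psi$ has square zero. Let $\E$ be its kernel on one half of $\cS(\Theta)$, the half being specified below. Our data give $(-1)^*\E\cong\E$. We call a section of $\E\otimes P_t$ a \emph{wave solution} with spectral parameter $t$. The set $\mathcal V$ of those $t$ that admit a nonzero wave solution is closed and symmetric.

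The edge filters $\cS$, with quotients $\bigwedge^k\mathcal I^\vee\otimes(\cS^+\oplus\cS^-)\otimes P_{-m}$ for $k=0,1,2$. Multiplication by $\psi$ raises $k$ by at most one, and induces the Koszul differential of $Y$ on the quotients. Hence the kernel of $\cS\to(\cS^+\oplus\cS^-)\otimes P_m|_Y$ is acyclic. Taking cycles in the half which maps to $\cS^+$, we obtain exact sequences
\begin{equation}\label{seq}
\begin{gathered}
0\to\mathcal K\to\E\otimes R\to\F\to0,\\
0\to\cS^-\otimes P_{-m}\to\mathcal K\to\cS^+\otimes\mathcal J_Y(\Theta_m)\to0,
\end{gathered}
\end{equation}
where $\mathcal J_Y$ is the ideal of $Y$.

\begin{lem}\label{count}
Let $\gamma^+$ be symmetric, and let $\pm r$ be the weights of $S^-$. Suppose that neither of the closed points $m\pm r$ lies on a curve in $\mathcal V$. Then the set $\{m+r,m-r\}\subset X$ is symmetric, and $4m=0$ in $X(R)$.
\end{lem}
\begin{proof}
Let $\mathcal P$ be the Poincar\'e bundle and $E_t$ the injective hull of the residue field at $t\in X$. Put
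\[
\HH^i_t(\mathcal G)=H^i\big(X\times X,(\mathcal G\boxtimes E_t)\otimes\mathcal P\big).
\]
This is a module over $\O_{X,t}\otimes R$. For a homogeneous bundle, $\HH^0_t(\M)$ is the part at $t$ of the module $(M,-a)$, and $\HH^1_t(\M)=0$. Also $\HH^i_t(\M(-\Theta))=0$ for $i<g$ \cite{Mu}. By the Koszul resolution, in degrees $i\le1$ we may replace $\mathcal J_Y(\Theta)$ by the bundle $\mathcal I$.

We have $\HH^0_t(\E)={\rm Hom}(\mathcal Q,E_t)$ for a coherent sheaf $\mathcal Q$ with support $\mathcal V$. So this module has finite length if $t$ lies on no curve in $\mathcal V$. For such $t$, the sequences (\ref{seq}) filter $\HH_t^0(\E)\otimes R$ with quotients
\[
\HH^0_t(\cS^-\otimes P_{-m}),\qquad \HH^0_t(\cS^+\otimes\mathcal I\otimes P_m),\qquad \HH^0_t(\F).
\]
The first two are free over $R$, hence so is the third.

To each of these modules attach its rank and the traces of the linear coordinates centered at $t$. These invariants are additive. Call a sheaf balanced if it has equal ranks and opposite traces at $t$ and $-t$. The sheaves $\E$ and $\F$ are balanced by their symmetry. The bundle $\cS^+\otimes\mathcal I\otimes P_m$ is balanced because it is self-dual. So $\cS^-\otimes P_{-m}$ is balanced, which is the assertion.
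\end{proof}

An irreducible curve $C\subset X$ will be called a \emph{Fay curve} if, for general $r,s\in C$, the restriction of $\theta_{r+s+t}/\theta_t$ to $Y_{r,s}$ does not depend on the general point $t\in C$, up to a constant factor.

\begin{lem}\label{fay}
Every irreducible curve $C\subset\mathcal V$ is a Fay curve.
\end{lem}
\begin{proof}
Take $R=\C$. Translate $z$ so that $\F\subset\M(\Theta)|_Y$, where $\M$ has $\O$ as a quotient. If $x,y$ are the points of the translated scheme $\G_2$, the kernel of $\M\to\O$ is $P_{x+y}$.

By (\ref{seq}), for general $t\in C$ the sheaf $\F\otimes P_t$ has a section $w_t\ne0$, and it extends to $X$ by Lemma \ref{Y}(b). It corresponds to a generator of $M$, because $\gamma^+$ is not homogeneous. So we may assume that $w_t$ projects to $\theta_t$. On $\Theta_t$ it is then a section $\eta_t$ of $\O(\Theta_{x+y+t})$, which cuts out the scheme attached to a translate of the length two support of $M$.

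For general $s,t\in C$ we have $w_s\wedge w_t=0$ on $Y$. So $\theta_t\eta_s$ vanishes on $Y\cap\Theta_s$. This scheme is the divisor on $Y_{x,s}$ of the second equation $\vartheta$ of $Y$. By Lemma \ref{Y}, $\theta_t\eta_s/\vartheta$ is a nonzero section of $\O(\Theta_{x+s+t})$ on $Y_{x,s}$, hence a multiple of $\theta_{x+s+t}$. This is the required property for the pair $(x,s)$.

Now repeat the argument on $Y_{x,s}$ with the proportional sections $w_t=(\theta_t,c_t\theta_{x+s+t})$, for suitable constants $c_t$. This replaces $x$ by a general point of $C$.
\end{proof}

\section{The spectral curve}

Let $C$ be a Fay curve, $f:\widetilde C\to C$ its normalization, and $\widehat C=\widetilde C\times_X\C^g$. We use the same letter for a point of these curves and for its image in $X$ or $\C^g$.

\begin{lem}\label{abel}
The curve $C$ is symmetric. If $\sigma$ is the involution induced by $-1$, then
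\begin{equation}\label{AP}
f^*P_{r+s}\cong\O(\sigma r+\sigma s-r-s),\qquad r,s\in\widetilde C .
\end{equation}
For general $r_1,r_2,r_3\in\widehat C$ with sum $\varrho$ we have
\begin{equation}\label{wick}
\theta(z)\,\theta(z+x+\varrho)=\sum_{j=1}^3\l_j(x)\,\theta(z+x+r_j)\,\theta(z+\varrho-r_j),\qquad x\in\widehat C,
\end{equation}
where $\l_j$ is a meromorphic section of $f^*P_{\varrho-r_j}$ with divisor $\sum_{i\ne j}(\sigma r_i-r_i)$.
\end{lem}
\begin{proof}
For general $r,s$ we have $\theta(z+x+r+s)=\l(x)\phi(z)\theta(z+x)$ on $Y_{r,s}\times\widetilde C$, where $\l$ is a meromorphic section of $f^*P_{r+s}$. By Lemma \ref{Y}(b), $\l$ has simple poles at $r,s$, and it can vanish only over $-r,-s$. Its degree is zero. So $C=-C$ and the two zeros are simple, which gives (\ref{AP}).

The Fay property on $Y_{r_1,r_2}$, for $t=r_3$ and $t=-x$, lifts to $X$ by the Koszul resolution. After the shift $z\mapsto z+x$ this is (\ref{wick}). Restricting to the common zeros of two of the functions $\theta(z+\varrho-r_j)$ identifies the remaining coefficient with a multiple of the corresponding $\l$.
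\end{proof}

Formula (\ref{AP}) says that $C$ has twice the minimal class (cf.\ \cite{W}). To obtain a Prym variety we must still pair the fixed points of $\sigma$. We use a residue computation of the kind familiar for Baker--Akhiezer functions.

\begin{lem}\label{pair}
Each fibre of $f$ contains an even number of fixed points of $\sigma$.
\end{lem}
\begin{proof}
Translation by a half-period preserves Fay curves, so we may assume that some fixed point maps to $0$. Then $f^*P_r\cong\O(\sigma r-r)$. By the see-saw principle there is a meromorphic function $k$ on $\widehat C\times\widehat C$, whose divisor is the preimage of $\{x=y\}-\{x=\sigma y\}$, such that
\[
k(x,y)\,\frac{\theta(z+x+y)}{\theta(z+x)\theta(z+y)}
\]
descends to $\widetilde C\times\widetilde C$. It is unique up to a constant and vanishes simply on the diagonal, so it is antisymmetric. The product $k(x,y)k(\sigma x,y)$ is constant, and we normalize it to be $1$.

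Put $\omega(x)=d_yk(x,y)|_{y=x}$. This differential is $\sigma$-invariant, and has poles only over the fixed points. Let $e\in\widehat C$ lie over a fixed point, with image $\e=(n+Bl)/2$. Since $e=\sigma e+2\e$, the quasi-periodicity of $k$ gives
\begin{equation}\label{ke}
k(e,y)=\pm\exp(\pi i(l,y)),
\end{equation}
with a locally constant sign. In a local coordinate at $e$ which is odd under $\sigma$, the function $k$ is a unit times $(y-x)/(y+x)$. Hence ${\rm res}_e\,\omega=\pm\frac12\exp(\pi i(l,\e))$.

Fix a small disc $D\subset\widehat C$. For general $y,y'\in D$ the differential
\[
k(x,y)\,\theta(z+y+x)\;k(\sigma x,y')\,\theta(z+y'-x)\;\omega(x)
\]
descends to $\widetilde C$. Its residues at $y'$ and $\sigma y$ are $-k(y',y)$ and $-k(y,y')$ times $\theta(z)\theta(z+y+y')$, so they cancel. Choose one lift $\e$ of each half-period, and put $\vartheta^\pm_\e(z)=\exp(\pm\pi i(l,z))\,\theta(z\pm\e)$. The residue theorem gives
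\begin{equation}\label{iso}
\sum_\e n_\e\exp(\pi i(l,\e))\,\vartheta^-_\e(z+y')\,\vartheta^+_\e(z+y)=0,
\end{equation}
where $n_\e$ is a sum of signs, one for each fixed point over $\e$.

Fix general $z_0$ and $y'$. Then (\ref{iso}) says that a certain linear combination $s$ of the $\vartheta^+_\e$ vanishes on $z_0+D$. In (\ref{wick}) we have $\l_j(x)=c_j/\prod_{i\ne j}k(x,r_i)$ with constants $c_j$. Put $x=e$ and take $r_j\in D$. By (\ref{ke}), each $\vartheta_\e^+$, and therefore $s$, satisfies
\[
\theta(z)\,s(z+\varrho)=\sum_jc_j\,\theta(z+\varrho-r_j)\,s(z+r_j).
\]
By induction, $s$ vanishes at $z_0$ plus any sum of $2i+1$ points of $D$, for $i\le g$. For $i=g$ these sums contain an open set, because $C$ generates $X$. So $s=0$. Theta-functions with distinct characteristics are linearly independent, so every $n_\e$ is zero.
\end{proof}

\begin{cor}\label{prym}
If $X$ contains a Fay curve, then $X$ is a generalized Prym variety.
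\end{cor}
\begin{proof}
Glue the fixed points in pairs with the same image. We obtain a nodal curve $C'\to X$ with an involution whose fixed points are the nodes, and which does not exchange their branches. By \cite{B}, its Prym variety $(P,\Xi)$ is a generalized Prym variety. Moreover, $P\to{\rm im}(1-\sigma)\subset J(\widetilde C)$ is an isogeny which pulls the canonical polarization back to $2\Xi$.

The transpose $\hat f:b\mapsto f^*P_{-b}$ of $f_*:J(\widetilde C)\to X$ factors through $P$. By (\ref{AP}), $\hat ff_*=1-\sigma$. Since $f_*$ is onto, $\hat f$ has image ${\rm im}(1-\sigma)$ and $f_*\hat f=2$. So $X\to P$ is an isogeny which pulls $\Xi$ back to $\Theta$. It is therefore an isomorphism.
\end{proof}

\section{A quadratic relation on the theta-divisor}

Let $\G$ be as in Theorem \ref{main}, and put $A=\O_\G$. There are no trisecants, so the form $c(uu')$ on $A$ is nondegenerate. We take $H=A\oplus A$ with the quadratic form $c(uu')$, the operators $(a,-a)$ and the vector $h=(1,1)$. Exchanging the summands gives the required symmetry.

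Let $\G_2\subset\G_R$ be flat of length two, with points $a_1,a_2$. Its ideal is $\nu A_R\cong A'$, where $A'=A_R/{\rm Ann}\,\nu$ is the algebra of the residual scheme, with points $a_3,a_4$. We choose the generator $\nu$ with $c(\nu)=0$, and denote the conjugation of the quadratic algebra $A'$ by a bar. Since $K$ embeds $\G$, we have $a_i+a_j\ne0$ for $i\ne j$.

The module $I=0\oplus{\rm Ann}\,\nu$ is an edge. On $Y$ define $\varphi,\chi\in A'$ by
\[
\theta(z+a)=\nu\varphi,\qquad \theta(z-a)=\chi .
\]
Equation (\ref{hir}) says that $\varphi=\phi\bar\chi$ with $\phi$ a scalar. By Lemma \ref{Y}(b), $\chi$ and $\phi$ are generically invertible. The pair $(\varphi,\bar\chi)$ identifies $I^\perp/I$ with $A'\otimes R^2$. The two factors have weights $\pm\frac12(a_3-a_4)$ and $\pm\frac12(a_3+a_4)$, and the two lines are $[\bar\chi]$ and $[\phi:1]$. Neither is a homogeneous subbundle, so either may serve as $\gamma^+$. Moreover,
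\begin{equation}\label{symm}
\begin{aligned}
&[\bar\chi]\text{ is symmetric if the line spanned by }\chi\cdot\iota^*\chi\text{ is constant},\\
&[\phi:1]\text{ is symmetric if }\phi\cdot\iota^*\phi\text{ is constant}.
\end{aligned}
\end{equation}
In the first case $\Phi$ is conjugation followed by multiplication by a unit. In the second it is antidiagonal.

Until the end of Lemma \ref{dich} we take $R=\C$. We call $\G_2$ \emph{good} if it is non-reduced or if $2a_1\ne2a_2$. For $z\in\Theta$ consider the $3\times3$ determinant
\[
\Delta(e,e')=\det\big(\theta(z+x-y)\big)_{x\in\G_2\sqcup\{e\},\ y\in\G_2\sqcup\{e'\}},
\]
computed in a basis of $\O_{\G_2}$. It vanishes for $e\in\G_2$ and for $e'\in\G_2$. So its restriction to $\G\times\G$ is $\nu\otimes\nu$ times an element of $A'\otimes A'$. Let $\Delta^+\in A'$ be the image of that element under multiplication, and let $\Delta^-\in A'$ be the image of $\Delta(-a,-a)$. The components of $\Delta^\pm$ are even sections of $\O_\Theta(3\Theta)$.

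At a point $z+a_1$ with $z\in Y$, expansion of the determinant gives
\[
\Delta(e,e')=\rho(z)\,\theta(z+e)\,\theta(\iota z+e').
\]
Here $\rho$ is a nonzero constant times $\theta(z+2a_1-a_2)$ or $\p_U^2\theta(z+a_1)$. At such points, therefore,
\begin{equation}\label{onY}
\Delta^+=\rho\,\varphi\cdot\iota^*\varphi,\qquad \Delta^-=\rho\,\chi\cdot\iota^*\chi .
\end{equation}
If $\G_2$ is good, then $\rho\not\equiv0$ on $Y$ by Lemma \ref{Y}, so $\Delta^\pm$ are generically invertible.

\begin{lem}\label{quad}
If $\G_2$ is good, then $\Delta^+\Delta^-$ is a scalar in $A'$ for every $z\in\Theta$.
\end{lem}
\begin{proof}
Fix a general $z\in\Theta$, and consider the elements
\[
T=\theta(z+a\otimes1-1\otimes a),\qquad T_\pm=\theta\big(z\pm(a\otimes1+1\otimes a)\big)
\]
of $A\otimes A$. The tensors $T_\pm$ are symmetric, and $T$ vanishes on the diagonal. Translating (\ref{hir}) gives
\begin{equation}\label{eight}
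(1\otimes c)(T_+T)=0,\qquad(1\otimes c)(T_-T^{\,t})=0 .
\end{equation}
The elements $\Delta^\pm$ are polynomials in $T$ and $T_\pm$.

Suppose first that $A$ is reduced. In this case we use only the properties of $T,T_\pm$ just listed. Put $a_{-i}=-a_i$ and $t_{i,j}=\theta(z+a_i+a_j)$. Let $c_1,\dots,c_4$ be the coefficients of $c$. Multiplying $t_{\pm i,\pm j}$ by $\sqrt{c_i}\sqrt{c_j}$, we may assume that all $c_i=1$. With $F_j(i)=t_{i,j}t_{i,-j}$, equations (\ref{eight}) become
\[
\sum_{j\ne|i|}F_j(i)=0,\qquad i=\pm1,\dots,\pm4 .
\]
Put $\alpha=t_{1,-2}$, $\beta=t_{2,-1}$ and $\Delta_j=\alpha\, t_{2,-j}t_{j,-1}+\beta\, t_{1,-j}t_{j,-2}$. We must show that $\Delta_3\Delta_{-3}=\Delta_4\Delta_{-4}$.

Let $M_{ij}=F_j(i)F_j(-i)=M_{ji}$. The product of the equations for $i=\pm3$ gives
\[
\Delta_3\Delta_{-3}=\alpha^2F_3(2)F_3(-1)+\beta^2F_3(1)F_3(-2)+\alpha\beta(M_{34}-M_{13}-M_{23}),
\]
and similarly with $3$ and $4$ exchanged. That is, $\Delta_j\Delta_{-j}=u_ju_j'+\alpha\beta M_{34}$ for $j=3,4$, where
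\[
u_j=\alpha F_j(2)-\beta F_j(1),\qquad u'_j=\alpha F_j(-1)-\beta F_j(-2).
\]
The equations for $i=\pm1,\pm2$ give $u_3+u_4=u_3'+u_4'=0$. This proves the reduced case.

In general we claim that (\ref{eight}), as linear systems for $T_\pm$, have maximal rank. By the symmetry $z\mapsto-z$ it is enough to treat the first. If its rank is not maximal, then $(\l\otimes1)T$ is skew for some $0\neq\l\in A$.

If $\l$ is a unit, then $T$ has zero determinant on every subscheme of length three. This contradicts the invertibility of $\Delta^+$. If $\l$ vanishes at a point $p$, evaluation of the second factor at $p$ gives $\l\,\theta(z+a-p)=0$. So $\l$ is supported at $p$, and $p$ is a multiple point. Let $\l_0$ be the initial form of $\l$, which has positive degree, and let $\mu\ne0$ be the linear part of $\theta(z+a-p)$. Skewness then gives $\l_0\otimes\mu+\mu\otimes\l_0=0$, which is impossible. The claim follows.

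The pair $\G_2\subset\G$ is a flat limit of reduced pairs. This is clear in case (ii). In case (iii), regard $\G$ as the intersection of a conic with a pair of lines, one of which cuts out $\G_2$, and move these curves. Extend $c$ and $T$ to the family, keeping $T$ zero on the diagonal. By the claim, $T_\pm$ extend to solutions of (\ref{eight}). The lemma now follows from the reduced case by continuity.
\end{proof}

\begin{lem}\label{dich}
If $\G_2$ is good, then $[\bar\chi]$ or $[\phi:1]$ is symmetric.
\end{lem}
\begin{proof}
By Lemma \ref{quad}, $\Delta^+=u\,\overline{\Delta^-}$ for an even rational function $u$ on $\Theta$. Let $\delta$ and $u'\delta$ be the components of $\Delta^-$, in a basis for which $\delta\not\equiv0$ on $Y+a_1$. By (\ref{symm}) and (\ref{onY}), it is enough to show that $u$ or $u'$ is constant.

Suppose that neither is. The sections $\delta,u\delta,u'\delta,uu'\delta$ are regular, so the sum of the polar divisors of $u$ and $u'$ is at most ${\rm div}\,\delta\sim3\Theta$. By Lemma \ref{classes}(b), one of the two functions has the form $w=\p_V\theta/\p_W\theta$ with $V,W$ independent.

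If $\G_2$ is reduced, then (\ref{onY}) and evenness give $w(z+a_1)=w(z+a_2)$ on $Y$. If $\G_2$ is non-reduced with tangent vector $U$, write a prime for $\p_U$. Then, up to a constant,
\[
\Delta(e,e')=\theta''\Pi-\theta'\Pi'+(\theta')^2\theta_{e-e'},\qquad \Pi=\theta_{e-a_1}\theta_{a_1-e'} .
\]
On $Y+a_1$ the field $\p_U$ is tangent to $\Theta$, and $\Delta'=(\theta'''/\theta'')\Delta$ for all $e,e'$. So $w'=0$ there. In both cases the Jacobian determinant of the equations of $Y$ with respect to $V,W$ vanishes on $Y$. This contradicts Lemma \ref{Y}(c).
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} By Corollary \ref{prym}, it is enough to derive a contradiction from the assumption that $X$ has no Fay curve. By Lemma \ref{fay}, the conclusion of Lemma \ref{count} then holds for every symmetric line. Note that any connected component of $\G$ may be replaced by its negative.

Suppose first that such changes can make $a_1+a_2+a_3+a_4=0$. Take any $\G_2$, over either ring $R$. In $A'$ the vector $2m+a+\bar a$ is a period. So $\iota^*\chi=\theta(z+2m+a)$ is proportional to $\bar\chi$ times a constant unit. By (\ref{symm}), the line $[\bar\chi]$ is symmetric. Hence $4m=0$ in $X(R)$.

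If $\G$ is reduced, this gives $2a_i=-2a_j$ for all $i\ne j$, so $\G$ is exceptional. In case (ii), write $A=\C[x]/\prod(x-x_i)$ with $x_2=x_3$, and define $\G_2$ by $(x-x_1)(x-x_2-\epsilon)$. In case (iii), define it by $y-\epsilon$. In both cases $m$ depends nontrivially on $\epsilon$, because $\G$ is embedded in $X$. This contradicts $4m=0$.

Suppose now that the sum cannot be made zero. If $\G$ is non-reduced, choose a non-reduced $\G_2$. If $\G$ is reduced, a good $\G_2$ exists after a change of sign, since $\G$ is not exceptional. By Lemmas \ref{dich} and \ref{count}, the set $\{m+r,m-r\}$ is symmetric, where $2r=a_3+a_4$ or $2r=a_3-a_4$. Since $2m=a_1+a_2\ne0$, we get $2m\pm2r=0$.

For $2r=a_3+a_4$ this says that the sum is zero. For $2r=a_3-a_4$ we have $a_3\ne a_4$, so one of these is a simple point of $\G$, and changing its sign makes the sum zero. Either case is a contradiction. \qed

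\section{The BKP equation}

We now prove Theorem \ref{bkp}. For a power series $\tau(t_1,t_3,t_5)$ put $\tau_k=\p_1^k\tau(0)$, and let a dot stand for $\p_3$. At $t=0$, half of the left side of (\ref{bkpeq}) is
\begin{equation}\label{form}
\tau_0\ell_0+\tau_1\ell_1+5\big[\,3\tau_2(\tau_4-\dot\tau_1)-(\tau_3-\dot\tau_0)(2\tau_3+\dot\tau_0)\big],
\end{equation}
where $\ell_0=\tau_6+\cdots$ and $\ell_1=-6\tau_5+\cdots$ are linear forms. This quadratic form has rank eight. Let $H$ be the quotient of the ring of power series by its radical. Put $a=t_1U+t_3V+t_5W$ and $h=e^Q$. The substitution $t\mapsto-t$ changes the sign of four of the eight coordinates. So we have data as in Section 3.

Over $R=\C[\epsilon]/(\epsilon^2)$ take the edge with
\[
I^\perp=\{\tau_0=\tau_1+\epsilon\tau_2=0\}.
\]
This is the ideal $((t_1-\epsilon)^2,t_3,t_5)$, so $m=\epsilon U$. On $I^\perp/I$ the form (\ref{form}) is five times the determinant of a matrix whose first column is $(3\tau_2,\ \tau_3-\dot\tau_0)$. Hence one of the two lines, which we take as $\gamma^+$, has the affine coordinate
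\[
\gamma=(\tau_3-\dot\tau_0)/\tau_2 .
\]
Modulo $\epsilon$ we have $\tau_2=\p_U^2\theta\not\equiv0$ on $Y$, and the period $n+Bl$ changes $\gamma$ by $-6\pi i(l,U)$. So $\gamma$ is not constant, and the only homogeneous line subbundle of $\cS^+$ is $\gamma=\infty$. The assumptions of Section 3 are satisfied.

On $Y$ modulo $\epsilon$ we have $\p_U\tau_2=\tau_3$ and $\p_U(\tau_3-\dot\tau_0)=\tau_4-\dot\tau_1-\kappa\tau_2$, where the constant $\kappa$ is determined by $Q$. The vanishing of (\ref{form}) thus becomes the Riccati equation
\[
\p_U\gamma=-\tfrac13\gamma^2-\kappa .
\]
Since $\gamma$ is an odd function of $z$, on $Y$ we obtain
\[
\gamma(\iota z)=-\gamma(z+2\epsilon U)=-\gamma+2\epsilon\big(\tfrac13\gamma^2+\kappa\big).
\]
The right side is a constant M\"obius transformation of $\gamma$ over $R$. As $\gamma$ is not constant, this transformation conjugates the unipotent monodromy of $\cS^+$ to its inverse. So $\gamma^+$ is symmetric.

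All weights vanish modulo $\epsilon$, and $4m=4\epsilon U\ne0$. By Lemmas \ref{count} and \ref{fay}, there is a Fay curve through the origin. By Corollary \ref{prym}, $X$ is the Prym variety of the curve $C'$.

Let $f(x)=0$. If $\sigma$ had no fixed point, then (\ref{AP}) would give $2x\sim2\sigma x$ with $x\ne\sigma x$. Both curves of the cover would then be hyperelliptic, and $X$ would be a Jacobian \cite{Mum}. So $C'$ has a node. Normalizing it gives a double cover with two smooth branch points and the same Prym variety. \qed

\end{document}
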